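# List colouring squares of planar graphs: the exact bound and the 5/4 threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the square of every $K_{3,t}$-minor-free graph of sufficiently large maximum degree $\Delta$ is $(\lfloor 3\Delta/2\rfloor+1)$-choosable, as conjectured by Havet, van den Heuvel, McDiarmid and Reed. We also show that its chromatic number equals its clique number whenever it exceeds $(5/4+\varepsilon)\Delta$, and that $5/4$ is best possible. The same theorem gives Borodin's Cyclic Colouring Conjecture for large face size, for lists and on every surface. Finally, in every proper minor-closed class, the list and fractional chromatic numbers of each fixed power agree asymptotically.

## 1. Introduction

The power $G^d$ joins the vertices at distance at most $d$ in $G$. We write $\chi$, $\mathrm{ch}$, $\chi_f$ and $\omega$ for the chromatic, list chromatic, fractional chromatic and clique numbers.

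Wegner [17] conjectured that $\chi(G^2)\le\lfloor 3\Delta/2\rfloor+1$ for every planar graph of maximum degree $\Delta\ge 8$, and gave examples attaining this bound. Molloy and Salavatipour [15] proved the bound $\lceil5\Delta/3\rceil+78$. Havet, van den Heuvel, McDiarmid and Reed [9] proved $\mathrm{ch}(G^2)\le(3/2+o(1))\Delta$ for $K_{3,t}$-minor-free graphs. For suitable $t$, these include all graphs on a fixed surface.

A recent preprint [18] proves Wegner's conjecture for sufficiently large $\Delta$. Its announced theorem concerns ordinary colourings of planar graphs; we have not seen its proof and do not use it. For list colouring, and for other surfaces, the bound of [9] is to our knowledge the best known for large $\Delta$.

**Theorem 1.** For every $t$ and $\varepsilon>0$ there is $\Delta_0$ such that every $K_{3,t}$-minor-free graph $G$ of maximum degree $\Delta\ge\Delta_0$ satisfies

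- (a) $\mathrm{ch}(G^2)\le\lfloor 3\Delta/2\rfloor+1$;
- (b) $\chi(G^2)\le\max\{\omega(G^2),\,(5/4+\varepsilon)\Delta\}$;
- (c) $\mathrm{ch}(G^2)\le\max\{\omega(G^2)+1,\,(5/4+\varepsilon)\Delta\}$.

Part (a) is Conjecture 6.2 of [9]. Part (b) determines $\chi(G^2)$ exactly for every graph above the threshold, in analogy with Goldberg's theorem on edge colouring [7]. The constant $5/4$ is optimal even for planar graphs: replacing each edge of a 5-cycle by $n$ paths of length two gives $\Delta=2n$, $\omega(G^2)\le 2n+5$ and $\chi(G^2)\ge 5n/2$.

A *cyclic colouring* of an embedded graph gives distinct colours to vertices on a common face. Borodin [4] conjectured that $\lfloor 3D/2\rfloor$ colours suffice for plane graphs whose faces have at most $D$ vertices, which would be tight. This was known for $D\in\{3,4,6\}$ (see [10]). The best general bounds we know of are $\lceil 5D/3\rceil$, by Sanders and Zhao [16], and $(3/2+o(1))D$, by Amini, Esperet and van den Heuvel [3].

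**Theorem 2.** For every surface and all sufficiently large $D$, every graph embedded in that surface with at most $D$ vertices on each face has a cyclic colouring from any lists of size $\lfloor 3D/2\rfloor$.

The equality $\mathrm{ch}(G^2)=\chi(G^2)$ can fail for planar graphs [8]. Problem 6.3 of [9] asks whether $\mathrm{ch}(G^2)=(1+o(1))\chi_f(G^2)$ for $K_{3,t}$-minor-free graphs. We prove this for all excluded minors and all powers.

**Theorem 3.** For all $q$, $d\ge2$ and $\varepsilon>0$, every $K_q$-minor-free graph $G$ of sufficiently large maximum degree satisfies $\mathrm{ch}(G^d)\le(1+\varepsilon)\chi_f(G^d)$.

Question 6.1 of [9] asks which constant replaces $3/2$ in other minor-closed classes. We answer it for an infinite family of classes.

**Theorem 4.** Fix $q,t$ and $s\ge2$. If $G$ has no $K_q$ minor and no $K_{s+1,t}$ subgraph, then $\mathrm{ch}(G^2)\le(s-1+1/s+o(1))\Delta$. If a projective plane of order $s-1$ exists and $t>s^2-s+1$, the constant is optimal, even for the clique number of squares of $K_{s+1,t}$-minor-free graphs.

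We do not compute the degree thresholds, and the small cases of the conjectures of Wegner and Borodin are not addressed. We do not know whether the $+1$ in Theorem 1(c) is needed.

The use of edge colouring and Edmonds' theorem for this problem comes from [9]. Giving each colour a random independent set follows Alon, Tuza and Voigt [2] and Kahn [12]. Step 4 of Lemma 5 uses the rounding scheme of Kleinberg and Tardos [14].

## 2. Tools

Consecutive vertices of a walk may be adjacent or equal. Given a linear order of the vertices of a graph, let $W_r[v]$ be the set of vertices $a$ such that some walk of length at most $r$ from $v$ to $a$ has $a$ as its smallest vertex.

Besides Hall's theorem, Hoeffding's inequality and the Lovász Local Lemma, we use four results.

**(T1)** [11] For all $q,r$ there is $c$ such that every $K_q$-minor-free graph has a vertex order with $|W_r[v]|\le c$ for all $v$.

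**(T2)** [13; 1, Theorem 1] For all $q$ and $\delta>0$ there is $R_0$ with the following property. Every $K_q$-minor-free graph $H$ has a random vertex partition in which any two vertices of a part have distance at most $R_0$ in $H$, and the ends of each edge are separated with probability at most $\delta$.

**(T3)** [5] The fractional chromatic index of a loopless multigraph is the maximum of its maximum degree and of $2e(X)/(|X|-1)$ over odd vertex sets $X$ with $|X|\ge3$. Here $e(X)$ counts the edges inside $X$.

**(T4)** [6] A hypergraph of maximum degree at most $\Delta$, with possibly repeated edges of size at most $s$, has fractional chromatic index at most $(s-1+1/s)\Delta$. This is the LP dual of the weighted theorem of [6] for uniform hypergraphs, after padding small edges with new vertices.

## 3. From fractional colourings to palettes

The next lemma turns a fractional colouring into a locally defined random set. The set need not be independent, but each vertex is chosen often enough to pay for the conflicts that remain.

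**Lemma 5.** For every integer $c\geq1$ and $\varepsilon\in(0,1)$ there are $\eta>0$ and $R$ such that the following holds for all large $D$. Let $H$ be a $K_c$-minor-free graph whose vertex set $V$ is partitioned into at most $c$ *sorts*. Let $C_i\subseteq M_i\subseteq V$, for $1\le i\le n$, satisfy:

- $|C_i|\le D$;
- any two vertices of $M_i$ have distance at most $c$ in $H$;
- $M_i$ meets at most $c$ of $M_1,\dots,M_i$.

Let $\Gamma$ be the graph on $V$ joining each vertex of $C_i$ to every other vertex of $M_i$, for all $i$. Suppose $D\le k\le cD$ and $k\ge(1+\varepsilon)\chi_f(\Gamma)$. Then there are a spanning subgraph $\Gamma_0$ of $\Gamma$, a function $f\ge0$ on $V$, and a random set $J\subseteq V$ such that:

- (i) Two vertices of $J$ adjacent in $\Gamma$ are adjacent in $\Gamma_0$ and have the same sort.
- (ii) $k\Pr(v\in J)\ge f(v)+\eta D$ for every $v$.
- (iii) In some order of $V$, each $v$ has at most $f(v)$ earlier $\Gamma_0$-neighbours. If $C_i=M_i$ for all $i$, this holds in every order.
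- (iv) $k\Pr(J\cap C_i\cap Y\ne\emptyset)\le|C_i\cap Y|+\varepsilon D$ for every $i$ and every union $Y$ of sorts.
- (v) $J\cap A$ and $J\cap B$ are independent whenever $\mathrm{dist}_H(A,B)>R$.

*Proof.* Put $b=c3^c$. Choose positive constants $\alpha,\delta,\theta,\eta$ in this order, each sufficiently small in terms of $c$, $\varepsilon$ and its predecessors. We may assume every $M_i$ is nonempty.

**Step 1: classes.** Each vertex $v$ lies in at most $c$ sets $M_i$. Its *word* consists of its sort, followed by one letter for each such $i$, in increasing order. The letter is $(i,1)$ if $v\in C_i$ and $(i,0)$ otherwise. Prefixes always include the sort. Let $V_\sigma$ be the set of vertices whose word has prefix $\sigma$. The third hypothesis gives:

$(*)$ The words of vertices of $M_i$ have at most $b$ distinct prefixes involving only indices at most $i$.

A prefix is a *seed* if its last letter, and no other, has the form $(i,1)$. Call a seed $\sigma$ *active* if $|V_\sigma|\ge\delta D$. Recursively, call a one-letter extension $\sigma'$ of an active prefix $\sigma$ active if $|V_{\sigma'}|>\theta|V_\sigma|$. For active $\sigma$, the set $V_\sigma$ lies in some $C_i$. It is therefore a clique of $\Gamma$, and $\delta\theta^cD\le|V_\sigma|\le D$.

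Let $U_\sigma$ be the set of vertices whose longest active prefix is $\sigma$. Call it a *class* if $|U_\sigma|\ge\delta|V_\sigma|$. Let $V_0$ be the set of vertices in no class. We claim that
$$|V_0\cap C_i|\le d_0:=(2b+c)\delta D .$$
Every vertex of $C_i$ has a seed involving only indices at most $i$. By $(*)$, inactive seeds contribute at most $b\delta D$ vertices. The same bound holds for the non-classes $U_\sigma$ whose prefix involves only indices below $i$. Any other $U_\sigma$ meeting $C_i$ has $V_\sigma\subseteq C_i$. These sets $V_\sigma$ have total size at most $cD$, so the corresponding non-classes contribute at most $c\delta D$. This proves the claim.

**Step 2: bins.** A class $U_\sigma$ is a disjoint union of *groups*: the sets $V_{\sigma'}$ for inactive one-letter extensions $\sigma'$, and one singleton for each vertex with word $\sigma$. Each group has size at most $\theta|V_\sigma|$. Merge the groups greedily into *bins* of size between $\theta|V_\sigma|$ and $3\theta|V_\sigma|$. A bin $B\subseteq U_\sigma$ then satisfies
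$$\delta\theta^{c+1}D\le|B|\le3\theta D,\qquad |B|/|U_\sigma|\le3\theta/\delta .$$
Call $B$ *foreign to $i$* if it meets $M_i$ but $i$ does not occur in $\sigma$. Such a bin contains a group $V_{\sigma'}$ with $\sigma'$ as in $(*)$. So at most $b$ bins are foreign to $i$.

Let $\Gamma_0$ consist of the edges of $\Gamma$ inside a bin or inside $V_0$. Put $f(v)=|B|$ for $v$ in a bin $B$, and $f(v)=2cd_0$ for $v\in V_0$. Directing edges from $M_i$ to $C_i$ orients $\Gamma[V_0]$ with outdegrees at most $cd_0$, so this graph is $2cd_0$-degenerate. If $C_i=M_i$ for all $i$, its maximum degree is at most $cd_0$. This gives (iii).

**Step 3: a global random set.** Let $p=(1+\varepsilon/2)/k\le1/\chi_f(\Gamma)$. Take a random independent set $I$ of $\Gamma$ containing each vertex with probability exactly $p$. Independently, each class $U_\sigma$ *nominates* one of its bins, choosing $B$ with probability $|B|/|U_\sigma|$. A bin is *chosen* if it is nominated and $I$ meets its class. Since classes are cliques, $B$ is chosen with probability $p|B|$.

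Put $v$ in $J_1$ if its bin is chosen and no other nominated bin is foreign to an index $i$ with $v\in M_i$. For $v\in B$,
$$\Pr(v\in J_1)\ge(1-3cb\theta/\delta)\,p|B|.$$

Suppose $u\in C_i$ and $v\in M_i$ belong to $J_1$ and lie in different bins. Both bins are nominated, so their classes are different and neither bin is foreign to $i$. Thus the class of $u$ lies in $C_i$ and the class of $v$ lies in $M_i$. Both meet the independent set $I$, a contradiction. Hence $J_1$ satisfies (i).

If $J_1$ meets $C_i\cap Y$, then either $I$ meets a class contained in $C_i\cap Y$, or a bin foreign to $i$ is chosen. This has probability at most $p(|C_i\cap Y|+3b\theta D)$.

Define $J_2$ as the following mixture. For each sort, with probability $\alpha$, it is the set of vertices of $V_0$ of that sort. With the remaining probability it is $J_1$. Then $J_2$ satisfies (i) and (iv).

**Step 4: localisation.** Apply (T2) to $H$ with parameter $\delta$, and let $\mu(Q)$ be the probability that $Q$ is a part. For each $Q$ with $\mu(Q)>0$, independently take an exponential random variable of rate $\mu(Q)$ and a copy $J_Q$ of $J_2$. Let $Q(v)$ be the set containing $v$ whose exponential variable is smallest. For an edge $uv$ of $H$,
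$$\Pr(Q(u)=Q(v))\ge\frac{1-\delta}{1+\delta}\ge1-2\delta .$$

Fix $a_i\in M_i$ for each $i$. Call $v$ *safe* if $Q(v)=Q(a_i)$ whenever $v\in M_i$. This has probability at least $1-2c^2\delta$. Let $J$ be the set of safe vertices $v$ with $v\in J_{Q(v)}$.

Since $J\cap M_i\subseteq J_{Q(a_i)}$, properties (i) and (iv) persist. Property (v) holds with $R=R_0+2c$. For $v$ in a bin $B$,
$$k\Pr(v\in J)\ge(1-2c^2\delta)(1-c\alpha)(1-3cb\theta/\delta)(1+\varepsilon/2)|B|\ge(1+\varepsilon/4)|B| .$$
For $v\in V_0$ we have $k\Pr(v\in J)\ge\alpha D/2$. In both cases (ii) follows. ∎

**Sampling.** Suppose also that $H$ has maximum degree at most $cD$, and that every vertex has a list $L(v)$ of size $k$. Take an independent copy $J_\gamma$ of $J$ for each colour $\gamma$, and define the *palette*
$$L^*(v)=\{\gamma\in L(v):v\in J_\gamma\}.$$
By (i), a colouring from the palettes that is proper on $\Gamma_0$ is proper on $\Gamma$. By (ii) and Hoeffding's inequality, the condition
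$$|L^*(v)|\ge f(v)+\eta D/2\tag{1}$$
fails with probability $e^{-\Omega(D)}$. By (v), each such event is mutually independent of all but $D^{O(1)}$ of the others. The Local Lemma therefore gives (1) for all $v$ simultaneously.

The same application can exclude $D^{O(1)}$ further bad events at each vertex $v$. It suffices that each has probability $\exp(-\Omega(D^{1/10}))$ and is determined by the sets $J_\gamma$ within distance $c$ of $v$.

## 4. The asymptotic theorems

*Proof of Theorem 3.* Use (T1) with $r=2d$, and let $D=\omega(G^d)>\Delta(G)$. For $a\in V(G)$ and integers $0\le j\le d/2$, put
$$C_{a,j}=\{v:a\in W_j[v]\},\qquad M_{a,j}=\{v:a\in W_{d-j}[v]\}.$$
Each $C_{a,j}$ is a clique of $G^d$. Splitting a path of length at most $d$ at its smallest vertex shows that the graph $\Gamma$ defined by these pairs is exactly $G^d$.

Order the pairs lexicographically. If $M_{a',j'}$ meets $M_{a,j}$ and $a'\le a$, then $a'\in W_{2d}[a]$. So the three hypotheses on the sets in Lemma 5 hold with $H=G$ and one sort. Directing edges from $M_{a,j}$ to $C_{a,j}$ shows that $\chi_f(G^d)=O(D)$. We may thus take $k=\lceil(1+\varepsilon/2)\chi_f(G^d)\rceil$. Choose palettes satisfying (1), and colour $\Gamma_0$ greedily in the order from (iii). ∎

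*Proof of Theorem 4.* Use (T1) with $r=3$. Let $h(v)$ be the smaller of $v$ and its $(s+1)$-st smallest neighbour, with $h(v)=v$ if there is no such neighbour. If $h(v)=a\ne v$, then $v$ is adjacent to $s+1$ vertices of $W_2[a]$. As there is no $K_{s+1,t}$ subgraph, each fibre of $h$ has size $O(1)$.

Put $C_w=M_w=\{v\in N(w):h(v)>w\}$. If $C_{w'}$ meets $C_w$ and $w'\le w$, then $w'\in W_2[w]$. Each vertex lies in at most $s$ of these sets, so (T4) gives $\chi_f(\Gamma)\le(s-1+1/s)\Delta$. Apply Lemma 5 with $H=G$ and $D=\Delta$, and choose palettes satisfying (1).

Colour the vertices in nondecreasing order of $h$. Suppose $u$ precedes $v$ and $u,v\in N[w]$. If $h(u)>w$, then $uv$ is an edge of $\Gamma$. Otherwise the walk $v,w,u,h(u)$ shows that $h(u)\in W_3[v]$. So $v$ has only $O(1)$ earlier $G^2$-neighbours that are not $\Gamma$-neighbours, and greedy colouring succeeds.

For sharpness, take the $s^2-s+1$ points of the projective plane. For each line add $n$ vertices adjacent to its $s$ points. Then $\Delta=sn$, and the $(s^2-s+1)n$ added vertices form a clique in the square. In a $K_{s+1,t}$ minor, one of the $t$ branch sets on the second side would contain no point. It would be a single vertex of degree $s$, which is impossible. ∎

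## 5. An exact theorem for clique systems

A *clique system of width $D$* in a graph $G$ consists of sets $C_x\subseteq N[x]$, for $x\in V(G)$, such that $|C_x|\le D$, and $x\in C_x$ whenever $x$ belongs to some $C_y$. A *colouring* of the system is a vertex colouring that is injective on each $C_x$.

For a triple $T=\{x,y,z\}$, let $S(T)$ be the set of vertices in at least two of $C_x,C_y,C_z$. Let $\partial T$ be the set of those in exactly one. The vertices of $S(T)$ need distinct colours, and
$$2|S(T)|+|\partial T|+|C_x\cap C_y\cap C_z|\le3D.\tag{2}$$

**Theorem 6.** For every $t$ and $\varepsilon>0$, the following holds for all large $D$. Consider a clique system of width $D$ in a $K_{3,t}$-minor-free graph, with lists of size $k\ge(5/4+\varepsilon)D$. Suppose every triple $T$ has $|S(T)|\le k$ and satisfies at least one of:

- (M1) $|S(T)|<k$;
- (M2) all vertices of $S(T)$ have the same list;
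- (M3) $\partial T\subseteq C_x$ for some $x\in T$;
- (M4) $\partial T=\{z,w\}$, where $z\in T$ and $z\notin C_w$.

Then the system has a colouring from the lists.

**Corollary 7.** For large $D$, lists of size $k=\lfloor3D/2\rfloor$ always suffice.

*Proof.* By (2), $|S(T)|\le k$, and equality forces $|\partial T|\le1$, giving (M3). ∎

*Proof of Theorem 1.* Take $C_x=N[x]$ and $D=\Delta+1$. Since $|S(T)|\le\omega(G^2)$, parts (b) and (c) follow from Theorem 6 with $\varepsilon/2$, using (M2) and (M1) respectively.

For (a), let $k=\lfloor3\Delta/2\rfloor+1$, so that $2k\ge3D-2$. In every triple $T$, some vertex is adjacent to both of the others or to neither. It then lies in all three sets or in $\partial T$, respectively. Thus (2) gives $2|S(T)|\le3D-1$, and so $|S(T)|\le k$.

Suppose $|S(T)|=k$ and (M3) fails. Then (2) forces $|\partial T|=2$, with no vertex in all three sets. Hence $\partial T=\{z,w\}$ with $z\in T$. Since (M3) fails, $w\notin N[z]$. So (M4) holds. ∎

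*Proof of Theorem 2.* Add a vertex $x_F$ inside each face $F$, adjacent to the vertices of $F$, and let $C_{x_F}$ be the set of those vertices. Put $C_v=\{v\}$ for each original vertex. The new graph embeds in the same surface, so Corollary 7 applies. ∎

**Remark.** In the $\Sigma$-colourings of [3], adjacent vertices need distinct colours, as do vertices in a common set $\Sigma(x)\subseteq N(x)$. Suppose the graph lies on a fixed surface and all $|\Sigma(x)|\le\beta$, with $\beta$ large. Put $C_x=\Sigma(x)\cup\{x\}$, and for each edge $uv$ add a common neighbour $w$ with $C_w=\{u,v\}$. Corollary 7 shows that lists of size $\lfloor3(\beta+1)/2\rfloor$ suffice.

This proves the two bounds of the form $3\beta/2+O(1)$ in [3, Conjecture 1.1]. It also proves the third bound there, $\lfloor3\beta/2\rfloor+1$, for large even $\beta$. That bound is false for $\beta=2n+1$. Take a cyclically oriented triangle, and give each pair of its vertices $n$ new common neighbours. For each vertex $x$ of the triangle, let $\Sigma(x)$ consist of its successor and its $2n$ new neighbours. All $3n+3$ vertices need distinct colours.

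## 6. Proof of Theorem 6

We contract the triples for which $S(T)$ is large. The remaining problem then has linear slack, and Lemma 5 applies. Most of each large set $S(T)$ is coloured in one step by Hall's theorem. Hall's condition can fail only if several vertices of $\partial T$ receive certain special colours, and we arrange that this never happens.

Assume $\varepsilon\le1/10$. We may assume $k\le2D$, since lists of size $2D$ make (M1) automatic. Implicit constants depend only on $t$ and $\varepsilon$.

### 6.1 Dense triples

Since $G$ has no $K_{3,t}$ subgraph, we have:

**(F1)** For distinct $x,y,z$, $|C_x\cap C_y\cap C_z|\le t+2$.

Write $C(A)=\bigcup_{x\in A}C_x$. Call a triple $T=\{x,y,z\}$ *dense* if $|S(T)|>(5/4+\varepsilon/2)D$. For such $T$, put $S_x=S(T)\setminus C_x$, and similarly define $S_y$ and $S_z$. These sets are disjoint, and $S_y\cup S_z\subseteq C_x$. Hence
$$D/4<|S_x|<3D/4,\qquad |C_x\cap S(T)|>D/2,\qquad|\partial T|<(1/2-\varepsilon)D.\tag{3}$$

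Distinct dense triples are disjoint. Suppose otherwise, for $T$ and $T'$. Let $x$ be their common vertex if they share only one, and otherwise let $x$ be the vertex of $T'\setminus T$. In both cases,
$$C_x\cap S(T')\subseteq C(T)\cap C(T'\setminus T).$$
By (F1), the right side has size at most $|\partial T|+O(1)$, contradicting (3).

Partition $V(G)$ into *units*: the dense triples and the remaining singletons. Write $[v]$ for the unit containing $v$. For a singleton unit $A$, put $S(A)=\emptyset$. Let $G^*$ be obtained from $G$ by making each dense triple a triangle.

**(F2)** For distinct $y,z$, every ball of radius 4 in $G^*-\{y,z\}$ contains $O(1)$ vertices of $C_y\cap C_z$.

Indeed, by (3), each added edge can be replaced by a path of length two avoiding $y$ and $z$. So it suffices to consider a ball of radius 8 in $G-\{y,z\}$. If $t$ vertices of $C_y\cap C_z$ had distance exactly $j\ge1$ from its centre, contracting the ball of radius $j-1$ would give a $K_{3,t}$ minor.

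**(F3)** Any three distinct vertices lie together in $C(T)$ for at most $t+2$ dense triples $T$.

Otherwise, choose $t$ of these triples that avoid the three vertices. By (3), we can add two vertices to each, obtaining disjoint connected sets that still avoid the three vertices. This gives a $K_{3,t}$ minor.

Order $V(G)$ by (T1) with $r=17$, and order the units by their smallest vertices. Let $\overline W_r[A]$ denote the sets $W_r$ in the quotient graph, where units are adjacent when an edge of $G$ joins them.

**(F4)** $|\overline W_5[A]|=O(1)$.

Each vertex has $O(1)$ smaller neighbours, so any two vertices of a dense triple have a common neighbour larger than both. A walk witnessing $A'\in\overline W_5[A]$ therefore lifts to a walk witnessing $\min A'\in W_{17}[\min A]$.

### 6.2 The colouring order

A unit $A$ *claims* a vertex $v$ if $v\in A\cup S(A)$, or if $v\in C(A)\cap C(A')\cap C(A'')$ for two distinct units $A',A''<A$. The *home* $h(v)$ is the smallest unit claiming $v$. Thus $h(v)\le[v]$, and $v$ lies in or has a neighbour in $h(v)$. Moreover,
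$$v\in C(A)\text{ for at most two units }A<h(v).\tag{4}$$

Call $u$ an *obstacle* for $A$ if $h(u)<A$, or if $h(u)=A$ and $u\notin S(A)\setminus A$. In particular, every vertex of $A$ is an obstacle for $A$. Let $R(A)$ be the set of obstacles $u$ for $A$ that end a walk of length at most 4 in $G^*$ which starts in $A$ and whose vertices other than $u$ all lie in units $\ge A$.

**Claim 1.** $|R(A)|=O(1)$.

*Proof.* First, for any unit $A'$, only $O(1)$ vertices with home $A'$ lie outside $S(A')\setminus A'$. Such a vertex $v$ lies either in $A'$, or in $C(A')\cap C(A_1)\cap C(A_2)$ for two smaller units. In the latter case $A_1,A_2\in\overline W_2[A']$, since $[v]\ge A'$. Now apply (F4) and (F1).

If $u\in R(A)$, extending its walk to $h(u)$ shows that $h(u)\in\overline W_5[A]$. So there are $O(1)$ possible homes $A'$. It remains to count those $u\in S(A')\setminus A'$ with $A'<A$. Their walks avoid $A'$, so (F2) applies. ∎

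Let $T=\{x,y,z\}$ be dense. For $v\in S_x\setminus T$, call $y$ and $z$ the *poles* of $v$, and let $B(v)$ be the ball of radius 3 about $v$ in $G^*-\{y,z\}$. Make the symmetric definitions for $S_y$ and $S_z$. The *bulk* $I_T$ is the set of these vertices $v$ for which $B(v)$ contains no obstacle for $T$. Vertices of $I_T$ have home $T$, so different bulks are disjoint. For singleton units, put $I_A=\emptyset$.

**Claim 2.** $|S(T)\setminus I_T|=O(1)$.

*Proof.* By (F1), we may ignore $T$ and the vertices in all three sets. If $B(v)$ contains an obstacle, take a nearest one, $u$. The walk from a pole through $v$ to $u$ shows that $u\in R(T)$, because a non-obstacle $w$ has $[w]\ge h(w)\ge T$. By (F2), each $u$ arises from only $O(1)$ vertices $v$. ∎

**Claim 3.** Suppose $v\in I_T\cap C(A)$ for a unit $A\ne T$. Then every vertex of $A\cup C(A)$ is a pole of $v$ or lies in $B(v)$. Also $A>T$.

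*Proof.* The unit $A$ is a clique of $G^*$ disjoint from $T$, which gives the first statement. If $A<T$, its vertices would be obstacles in $B(v)$. ∎

Put $\lambda=D^{1/10}$ and $m=\lceil\lambda^2\rceil$. A *transversal* of $T$ is a triple $\mathbf v=(v_x,v_y,v_z)$ with $v_w\in I_T\cap S_w$ for each $w\in T$. Choose $m$ disjoint transversals, called *tests*, with the following property: for each test vertex $v$, the ball $B(v)$ contains no other test vertex of $T$ and no vertex of $S(T)\setminus I_T$.

This can be done greedily. For $v\in I_T$, the set $B(v)$ is a ball in $G^*-T$. By (F2), each vertex of $S(T)\setminus I_T$ and each vertex already chosen excludes only $O(1)$ candidates. By (3) and Claim 2, each of the three positions starts with at least $D/4-O(1)$ candidates.

Define a linear order $\prec$ by sorting the vertices by home. Among those with a dense home $T$, put the non-bulk vertices first, then the test vertices, then the rest of $I_T$. By construction,
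$$\text{each test vertex }v\text{ is the }\prec\text{-first vertex of }B(v).\tag{5}$$

For a unit $A$ and a vertex $v$, define
$$C^-(A)=\{u\in C(A):h(u)\le A\}\setminus I_A,\qquad C^+(A)=\{u\in C(A):h(u)>A\},$$
$$\mathrm{Back}(v)=\{u\prec v:\ u\in C^-(A)\text{ and }v\in C(A)\text{ for some unit }A\}.$$
The sets $C^-(A)$, $I_A$, $C^+(A)$ partition $C(A)$ and occur in this order under $\prec$. For dense $T$, we have $C^+(T)\subseteq\partial T$. By Claim 3, no bulk vertex lies in any $C^+(A)$.

**Claim 4.** $|C^-(A)|=O(1)$ and $|\mathrm{Back}(v)|=O(1)$.

*Proof.* The first bound follows from $C^-(A)\subseteq R(A)\cup(S(A)\setminus I_A)$.

Let $A_0=h(v)$. By (4), the units $A\le A_0$ contribute $O(1)$ vertices to $\mathrm{Back}(v)$. Suppose $u$ is contributed by a unit $A>A_0$. There is a walk $a,v,x,x',u$ in $G^*$ with $a\in A_0$ and $x,x'\in A$. Since $h(u)\le A_0$, the vertex $u$ lies in $R(A_0)$, in $S(A_0)\setminus I_{A_0}$, or in $I_{A_0}$. The first two sets have size $O(1)$. In the last case $v\in I_{A_0}$ too, because $u\prec v$. The walk $v,x,x',u$ then avoids $A_0$, and (F2) applies. ∎

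### 6.3 Palettes

We apply Lemma 5 with $\varepsilon/10$, taking both sets of the pair indexed by $A$ to be $C^+(A)$. So $\Gamma$ is the union of the cliques on these sets. We check the hypotheses.

*Sets.* By (3), each $C^+(A)$ has size at most $D$. If $C^+(A')$ meets $C^+(A)$ and $A'\le A$, then $A'\in\overline W_2[A]$.

*Host graph.* Let $H$ be the spanning subgraph of $G$ with the edges $xv$ for which $v\in C_x\setminus\{x\}$ and $[x]\le h(v)$. By (4), its maximum degree is at most $D+9$. Any two vertices of a dense triple have a common $H$-neighbour in its bulk. Hence any two vertices of $C^+(A)\cup I_A$ have distance at most 4 in $H$.

*Sorts.* Colour the units greedily with $O(1)$ labels, so that distinct units with intersecting sets $C^+$ have different labels. Number the vertices of each dense triple $1,2,3$. For each dense $T$ with $v\in C^+(T)$, record the label of $T$ together with the number of the unique $x\in T$ with $v\in C_x$. The set of recorded pairs is the sort of $v$. The three sets $C^+(T)\cap C_x$, for $x\in T$, are then the intersections of $C^+(T)$ with disjoint unions of sorts.

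*Fractional bound.* By (4), we may regard each vertex $v$ as an edge whose ends are the units $A$ with $v\in C^+(A)$, supplying missing ends by new vertices of degree one. Then $\Gamma$ is the line graph of a multigraph of maximum degree at most $D$. Dense units have degree less than $D/2$ in it.

In (T3), sets of size at least five contribute at most $5D/4$. A set of size three containing a dense unit or a new vertex spans at most $(D+D+D/2)/2=5D/4$ edges. Three singleton units do not form a dense triple, so they span at most $(5/4+\varepsilon/2)D$ edges. Hence $(1+\varepsilon/10)\chi_f(\Gamma)\le k$.

Now sample the sets $J_\gamma$ as in Section 3. For $x$ in a dense triple $T$, put
$$P_x=\{\gamma:J_\gamma\cap C^+(T)\cap C_x\ne\emptyset\}.$$
By Lemma 5(i), the sets $P_x,P_y,P_z$ are pairwise disjoint.

For a transversal $\mathbf v$, let $X(\mathbf v)$ be the set of colours in some, but not all, of its three lists. Call $\mathbf v$ *narrow* if $|X(\mathbf v)|<\lambda$, and *wide* otherwise. Put
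$$U(\mathbf v)=\bigcup_{w\in T}\Bigl(L(v_w)\setminus\bigcup_{w'\in T\setminus\{w\}}P_{w'}\Bigr).$$
By disjointness, $U(\mathbf v)$ contains every colour common to the three lists.

**Claim 5.** The sets $J_\gamma$ can be chosen so that (1) holds and, for every dense $T$,
$$|L(v)\cap P_x|\le|\partial T\cap C_x|+\varepsilon D/4\quad\text{for all }v\in I_T,\ x\in T,\tag{6}$$
$$|U(\mathbf v)|\ge k+\lambda/10\quad\text{for every wide transversal }\mathbf v.\tag{7}$$

*Proof.* Let $p_x=\Pr(\gamma\in P_x)$. Lemma 5(iv) gives $kp_x\le|\partial T\cap C_x|+\varepsilon D/10$. So each instance of (6) fails with probability $e^{-\Omega(D)}$. By (3), we also have $p:=p_x+p_y+p_z\le1/2$.

Consider a colour $\gamma$ for which $Z=\{w\in T:\gamma\in L(v_w)\}$ is nonempty. It lies in $U(\mathbf v)$ with probability
$$1-p+\sum_{w\in Z}p_w=\sum_{w\in Z}\Bigl(p_w+\frac{1-p}{3}\Bigr)+(3-|Z|)\frac{1-p}{3}.$$
Summing over $\gamma$ gives $\mathbb E|U(\mathbf v)|\ge k+|X(\mathbf v)|/6$. Only the colours of $X(\mathbf v)$ contribute randomness, and they do so independently. By Hoeffding's inequality, each instance of (7) fails with probability $e^{-\Omega(\lambda)}$.

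Attach the $O(D^3)$ bad events for $T$ to one vertex of $I_T$, and apply the Local Lemma as in Section 3. ∎

Fix such a choice.

### 6.4 Special colours

For dense $T$, let $E(T)=\partial T\cap C^-(T)$, ordered by $\prec$. Fix a constant $c_1\ge1$ bounding all $|E(T)|$.

Let $X_T^*$ be the union of the sets $X(\mathbf v)$ over the narrow tests of $T$. Let $X_T$ be the set of colours that lie in $X(\mathbf v)$ for more than $m/(10c_1)$ narrow tests. Then $|X_T^*|=O(\lambda^3)$ and $|X_T|\le10c_1\lambda$.

Call $u\in E(T)$ *responsible for $T$* if it is not among the first two vertices of $E(T)$. If $T$ satisfies (M4), also call the second vertex of $E(T)$ responsible, if there is one.

Each vertex $u$ is responsible for $O(1)$ triples. Under the first rule, the first two vertices of $E(T)$ lie in $\mathrm{Back}(u)$, so Claim 4 and (F3) apply. Under the second rule, the vertex $z$ of (M4) lies in $\mathrm{Back}(u)\cup\{u\}$ and determines $T$.

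Let $Y_u$ be the union of the sets $X_T$ over the triples for which $u$ is responsible. For dense $T$, let $Y'_T$ be the set of colours that lie in $Y_v$ for more than $m/10$ of its $3m$ test vertices $v$. Put $Y'_A=\emptyset$ for singleton units. All these sets have size $O(\lambda)$.

**Claim 6.** If a test vertex $v$ is responsible for $T$, then its predecessors in $E(T)$ are exactly its two poles. Also, each dense triple contains at most one test vertex.

*Proof.* We have $h(v)\ne T$, since $v\in\partial T$. By Claim 3 and (5), every predecessor of $v$ in $E(T)$ is a pole of $v$. Suppose $v$ were the second vertex and (M4) held. Its predecessor lies outside $T$, so it must be $w$. Then $z=v\in C_w$, a contradiction. Thus $v$ has two predecessors, and they are its poles.

If two test vertices belonged to one dense triple, each would lie in the other's ball, contradicting (5). ∎

### 6.5 The colouring

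We construct a colouring $\varphi$ in the order $\prec$, treating each bulk in one step. Each vertex must avoid a set $\mathrm{Ban}(v)$ of $O(\lambda)$ colours:

- If $v$ is not a test vertex, then $\mathrm{Ban}(v)=Y_v\cup Y'_{[v]}$.
- If $v$ is a test vertex, its poles are coloured before its bulk. If both have colours in $Y_v$, then $\mathrm{Ban}(v)=Y_v$. Otherwise $\mathrm{Ban}(v)=\emptyset$, and we call $v$ *free*.

**Non-bulk step.** Give $v$ a colour from $L^*(v)$ that avoids:

- the colours of its earlier $\Gamma_0$-neighbours and of $\mathrm{Back}(v)$;
- the set $\mathrm{Ban}(v)$;
- the sets $X_T^*$ for the at most two dense triples with $v\in C^+(T)$.

At most $f(v)+O(\lambda^3)$ colours are excluded, so this is possible by (1).

**Bulk step.** For $T=\{x,y,z\}$ and $w\in T$, define
$$F_w=\bigl(P_w\setminus(X_T^*\cup\varphi(E(T)))\bigr)\cup\varphi(E(T)\cap C_w).$$
For $v\in I_T$ with poles $y,z$, put
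$$\widetilde L(v)=L(v)\setminus\bigl(F_y\cup F_z\cup\varphi(S(T)\setminus I_T)\cup\mathrm{Ban}(v)\bigr).$$
Give the vertices of $I_T$ distinct colours from these lists. Section 6.6 shows that this is possible.

**Claim 7.** At every stage, $\varphi$ is injective on the coloured part of each $C_x$ and of each $E(T)$.

*Proof.* Let $u\prec v$ lie in one such set, and let $A$ be the corresponding unit.

Suppose $v$ is in a bulk $I_T$, with poles $y,z$. Then $u\in C_y\cup C_z$. This is immediate if $A=T$. Otherwise, by Claim 3, $u$ is a pole or a non-obstacle. A pole that lies in some set of the system lies in its own set, and a non-obstacle preceding $v$ lies in $S(T)\subseteq C_y\cup C_z$. As $u\prec v$, it follows that $u\in S(T)$ or $u\in E(T)\cap(C_y\cup C_z)$. The bulk step therefore gives $\varphi(v)\ne\varphi(u)$.

Suppose $v$ is not in a bulk. If $u\in C^-(A)$, then $u\in\mathrm{Back}(v)$. Otherwise $v\in C^+(A)$, and the common set is $C_x$ for some $x\in A$. If $u\in C^+(A)$, both vertices are coloured from their palettes, and Lemma 5(i) applies. If $u\in I_A$, then $x$ is a pole of $u$. The colour of $v$ lies in $P_x\setminus(X_A^*\cup\varphi(E(A)))\subseteq F_x$, which $u$ avoided. ∎

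**Claim 8.** When the bulk step for $T$ begins:

- (a) $F_x,F_y,F_z$ are pairwise disjoint.
- (b) At most two vertices of $E(T)$ have colours in $X_T$, and at most one if $T$ satisfies (M4).
- (c) At most $3m/10$ test vertices of $T$ are not free.

*Proof.* Part (a) follows from Claim 7 and the disjointness of $P_x,P_y,P_z$.

For (b), every responsible vertex avoids $X_T$ unless it is a free test vertex $v$. By Claim 6, such a vertex is third in $E(T)$ and is preceded by its poles. One of those poles has a colour outside $Y_v\supseteq X_T$, so the bound of two still holds. Under (M4) there is no third vertex, and the second vertex avoids $X_T$.

For (c), let $v$ be a test vertex of $T$ that is not free. By Claim 6, one of its poles is not a test vertex. The colour of that pole lies in $Y_v\setminus Y'_T$. Each of the at most three colours in $\varphi(T)\setminus Y'_T$ lies in $Y_v$ for at most $m/10$ test vertices $v$. ∎

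### 6.6 Hall's condition

Suppose the bulk step for $T$ fails. Then there is $W\subseteq I_T$ such that $\Lambda=\bigcup_{v\in W}\widetilde L(v)$ satisfies
$$|\Lambda|<|W|\le|S(T)|\le k.$$
Write $o_x=|\partial T\cap C_x|$, so that $o_x+o_y+o_z<D/2$.

For $v$ with poles $y,z$, the list $\widetilde L(v)$ contains all but $O(\lambda)$ colours of $L(v)\setminus(P_y\cup P_z)$. If $v$ is a free test vertex, it contains all but $O(1)$ of them. By (6),
$$|\widetilde L(v)|\ge5D/4-o_y-o_z .$$

If $W\subseteq S_x$, then (3) gives $|\Lambda|\ge3D/4>|W|$, a contradiction.

Suppose $W$ meets $S_y$ and $S_z$ but not $S_x$. We may assume $o_z\le o_y$, so $o_z<D/4$. A vertex of $W\cap S_y$ gives
$$|\Lambda|\ge D-o_x\ge|C_x\cap S(T)|\ge|W|,$$
again a contradiction.

By symmetry, $W$ therefore contains a transversal $\mathbf u$. We have $|U(\mathbf u)|\ge k-\lambda$: by (7) if it is wide, and because its lists share at least $k-\lambda$ colours if it is narrow. Hence $|W|>|\Lambda|\ge k-O(\lambda)$. So $W$ misses only $O(\lambda)$ vertices of $I_T$.

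Choose a test $\mathbf v$ such that:

- its three vertices lie in $W$ and are free;
- if it is narrow, then $X(\mathbf v)\cap\varphi(E(T))\subseteq X_T$.

By Claim 8(c), the first condition excludes at most $O(\lambda)+3m/10$ tests. The second excludes at most $c_1\cdot m/(10c_1)=m/10$. So such a test exists. It is narrow, since otherwise (7) would give $|\Lambda|\ge k+\lambda/10-O(1)>k$.

Let $\Lambda'=\Lambda\cup\varphi(S(T)\setminus I_T)$. Then $|\Lambda'|\le|S(T)|-1$, so
$$|L(v_w)\setminus\Lambda'|\ge k-|S(T)|+1\ge1\qquad\text{for each }w\in T.\tag{8}$$

Consider $\gamma\in L(v_x)\setminus\Lambda'$. As $v_x$ is free, $\gamma\in F_y\cup F_z$; say $\gamma\in F_y$. Then $\gamma\notin L(v_y)$, since otherwise Claim 8(a) would put $\gamma$ in $\widetilde L(v_y)\subseteq\Lambda$. Thus $\gamma\in X(\mathbf v)\subseteq X_T^*$. The definition of $F_y$ now forces $\gamma\in\varphi(E(T)\cap C_y)$, and the choice of $\mathbf v$ gives $\gamma\in X_T$. We have shown that
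$$L(v_x)\setminus\Lambda'\subseteq X(\mathbf v)\cap X_T\cap\varphi(E(T)\setminus C_x),\tag{9}$$
and symmetrically for $y$ and $z$.

Under (M2) or (M3), one of the right sides in (9) is empty, contradicting (8).

In the remaining cases, note that a colour of $X(\mathbf v)$ lies in at most two of the three lists. By (8) and (9), at least $\tfrac32(k-|S(T)|+1)$ vertices of $E(T)$ have colours in $X_T$. This means at least three vertices under (M1), and at least two under (M4). Both contradict Claim 8(b).

Every bulk step therefore succeeds. By Claim 7, $\varphi$ is the required colouring. This proves Theorem 6, and with it Theorems 1 and 2. ∎
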